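# The Lax conjecture for von Neumann algebras: matrix models for self-adjoint pencils and the optimal bound on spectral shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a,b$ be self-adjoint elements of an arbitrary tracial von Neumann algebra. We construct real symmetric $N\times N$ matrices $A,B$ such that the spectral distribution of every combination $xA+yB$ approximates that of $xa+yb$, with error $O(N^{-1/2}\log N)$. This proves the shuffle-word-embedding conjecture of Pascoe and Woerdeman. We characterize the families of distributions that occur, and show that the approximation fails for three operators. We also prove the sign property and a sharp rearrangement bound for spectral shift functions of all orders in semifinite algebras. The optimal constant in Koplienko's conjecture is $1/n!$.

## 1. Introduction

A *tracial von Neumann algebra* $(M,\tau)$ is a von Neumann algebra with a faithful normal tracial state. On matrices, $\operatorname{tr}$ is the normalized trace and $\operatorname{Tr}$ is the usual one. We write $\mu_X$ for the spectral distribution of a self-adjoint $X$, and
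$$a_\theta=a\cos\theta+b\sin\theta,\qquad A_\theta=A\cos\theta+B\sin\theta.$$
The Wasserstein distance is $W_1(\mu,\nu)=\sup\{|\int f\,d(\mu-\nu)|:f\in C^1,\ |f'|\le1\}$.

Let $S_{j,l}(a,b)$ be the sum of all words with $j$ letters $a$ and $l$ letters $b$. The *shuffle traces* $\tau S_{j,l}(a,b)$, the family $(\mu_{a_\theta})_\theta$, and the partition function $\tau e^{xa+yb}$ determine one another.

### Previous results

The Bessis–Moussa–Villani (BMV) conjecture, in the form of Lieb and Seiringer [LS], says that shuffle traces of positive matrices are nonnegative. Stahl [St] proved it. Heinävaara [He] found a stronger positivity property, the existence of tracial joint spectral measures. Pradhan and Skripka derived BMV-type theorems and positivity of higher-order spectral shift functions on Hilbert space, for Schatten perturbations [PS1] and for relatively Schatten perturbations of semibounded operators [PS2].

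These extensions use approximation by matrices. In a general von Neumann algebra such approximation is not available, since Connes' embedding problem has a negative answer [JNVWY]. Two matrix theorems about pencils were extended to all tracial von Neumann algebras by separate arguments:

- Horn's inequalities, by Bercovici, Collins, Dykema, Li and Timotin [BCDLT];
- the BMV theorem and Heinävaara's measure, by Păunescu, Rădulescu and Thom [PRT], with a refinement in [DHL].

The *shuffle-word-embedding conjecture* of Pascoe and Woerdeman [PW] asserts that shuffle traces can always be approximated simultaneously by those of matrices. Dinh [D] obtained cases in which the number $l$ of letters $b$ is fixed: $l=1,2,4$, and odd $l$ without norm control.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $a,b$ be self-adjoint elements of a tracial von Neumann algebra with $\|a_\theta\|\le1$ for all $\theta$. For every $N\ge2$ there are real symmetric $N\times N$ matrices $A,B$ such that, for all $\theta$,
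$$\|A_\theta\|\le1,\qquad W_1(\mu_{A_\theta},\mu_{a_\theta})\le \frac{C\log N}{\sqrt N}.$$

**Corollary 2 (the shuffle-word-embedding conjecture).** Let $a,b$ be self-adjoint elements of a tracial von Neumann algebra, with spectra in compact intervals $I,J$. There are real symmetric matrices $A_N,B_N$, with spectra in $I,J$, such that $\operatorname{tr}S_{j,l}(A_N,B_N)\to\tau S_{j,l}(a,b)$ for all $j,l$.

Thus every closed condition on the spectral distributions of a pencil that holds for matrices holds in every tracial von Neumann algebra. In particular, the BMV inequalities of [PRT] and the eigenvalue inequalities of [BCDLT] follow from their matrix versions.

The Lax conjecture, now a theorem [HV, LPR], describes the determinants of matrix pencils. The next theorem is its counterpart for von Neumann algebras. It gives a necessary and sufficient condition on the partition functions that the BMV conjecture concerns.

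**Theorem 3.** Let $(\mu_\theta)_{\theta\in\mathbb R}$ be probability measures on $[-1,1]$. The following are equivalent.

1. There are self-adjoint $a,b$ in a tracial von Neumann algebra with $\mu_\theta=\mu_{a_\theta}$ for all $\theta$.
2. There is a plurisubharmonic function $U$ on $\mathbb C^3$ such that $U(\lambda\xi)=U(\xi)+\log|\lambda|$ for $\lambda\in\mathbb C\setminus\{0\}$, and
$$U(s,\cos\theta,\sin\theta)=\int\log|s-t|\,d\mu_\theta(t)\qquad(s\in\mathbb C,\ \theta\in\mathbb R).$$
3. For every $N\ge2$ there are real symmetric $N\times N$ matrices $A,B$ with $\|A_\theta\|\le1$ and $W_1(\mu_{A_\theta},\mu_\theta)\le CN^{-1/2}\log N$ for all $\theta$.

Collins and Dykema [CD] showed that the approximation problem for pencils with *matrix* coefficients is equivalent to Connes' problem. With scalar coefficients, two operators is the exact limit.

**Theorem 4.** There are self-adjoint $a,b,c$ in a II$_1$ factor for which no sequence of triples of Hermitian matrices satisfies
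$$\operatorname{tr}(xA_k+yB_k+zC_k)^m\to\tau(xa+yb+zc)^m\quad\text{for all }x,y,z\in\mathbb R,\ m\in\mathbb N.$$

Finally we turn to spectral shift. Fix $n\ge1$ and put
$$\mathcal R_n(f,H,V)=f(H+V)-\sum_{k<n}\frac1{k!}\frac{d^k}{dt^k}f(H+tV)\Big|_{t=0},\qquad \Psi_L(v)=\frac{v^n-(v-L)_+^n}{n!},$$
where $v\ge0$ and $0\le L\le\infty$.

**Theorem 5.** Let $\tau$ be a faithful normal semifinite trace on a von Neumann algebra $M$. Let $H$ be self-adjoint and affiliated with $M$, and let $V=V^*\in M$ satisfy $\tau(|V|^n)<\infty$. There is a unique real $\eta_n\in L^1(\mathbb R)$ with $\tau\mathcal R_n(f,H,V)=\int f^{(n)}\eta_n$ for all Schwartz functions $f$. For every Borel set $\Omega$ of Lebesgue measure $L$,
$$
\begin{aligned}
0&\le\int_\Omega\eta_n\le\tau\Psi_L(|V|)&&(n\text{ even}),\\
-\tau\Psi_L(V_-)&\le\int_\Omega\eta_n\le\tau\Psi_L(V_+)&&(n\text{ odd}).
\end{aligned}\tag{1}
$$

In particular, $\eta_n\ge0$ if $n$ is even or $V\ge0$. Let
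$$\eta_n^0(\lambda)=\tau\big((|V|-\lambda)_+^{n-1}\big)/(n-1)!\qquad(\lambda>0)$$
be the spectral shift function of the pair $(0,|V|)$, with $t_+^0=\mathbf 1_{t>0}$. Splitting $\Omega$ according to the sign of $\eta_n$ gives $\int_\Omega|\eta_n|\le\int_0^{L}\eta_n^0$. By the Hardy–Littlewood–Pólya inequality,
$$\|\eta_n\|_p\le\|\eta_n^0\|_p\quad(1\le p\le\infty),\qquad\text{and in particular}\qquad\|\eta_n\|_1\le\frac{\tau(|V|^n)}{n!}.$$
Equality holds when $H=0$ and $V\ge0$.

The existence of $\eta_n$ for $n\ge3$ was Koplienko's conjecture. Potapov, Skripka and Sukochev [PSS] proved it, with an unspecified constant in place of $1/n!$. Our proof does not use their theorem. On Hilbert space, the sign property is due to [PS1], and it gives the sharp $L^1$ bound when $n$ is even or $V$ is sign-definite. The sharp $L^p$ bound for $n=1$ is due to Hundertmark and Simon [HS].

To my knowledge, three parts of Theorem 5 are new: the rearrangement bound at higher orders, the optimal constant for odd $n\ge3$ and indefinite $V$, and the sign property at all orders in semifinite algebras. Theorem 5 concerns bounded $V$, so it does not contain the relatively Schatten results of [PS2].

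### Method

We use two classical theorems.

**Helton–Vinnikov theorem** [HV, LPR]. Let $P(s,x,y)$ be a real homogeneous polynomial of degree $N$ with $P(1,0,0)=1$. If $P(\cdot,x,y)$ has only real roots for all real $x,y$, then $P=\det(s-xA-yB)$ for some real symmetric $N\times N$ matrices $A,B$.

**Hörmander's theorem** [Hö, Theorem 4.4.2]. Let $\varphi$ be plurisubharmonic on $\mathbb C^2$, and let $g$ be a $\bar\partial$-closed $(0,1)$-form with $\int|g|^2e^{-\varphi}<\infty$. Then $\bar\partial v=g$ has a solution $v\in L^2_{\rm loc}$ with
$$\int|v|^2e^{-\varphi}(1+|\zeta|^2)^{-2}\le\int|g|^2e^{-\varphi}.$$

We approximate a power of the Fuglede–Kadison determinant of the pencil by a polynomial without zeros in a bidisc. A reflection turns this into a polynomial to which the Helton–Vinnikov theorem applies. Using $\bar\partial$-estimates to keep zeros away from a given set follows Duval and Sibony [DS]. The reflection is the usual one for rational inner functions [R]. The coordinates are a variant of those of the symmetrized bidisc; compare [PaS].

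## 2. Proofs of Theorems 1 and 3 and Corollary 2

Theorem 1 is the implication (1)⇒(3) of Theorem 3.

**(1)⇒(2).** Put $U(s,x,y)=\tau\log|s-xa-yb|$. Only plurisubharmonicity needs proof, and we recall the argument of Brown [Br]. For $X=X_0+\zeta Y$ with $X_0,Y\in M$, and $\varepsilon>0$,
$$\partial_\zeta\partial_{\bar\zeta}\,\tau\log(X^*X+\varepsilon)=\varepsilon\,\tau\big((X^*X+\varepsilon)^{-1}Y^*(XX^*+\varepsilon)^{-1}Y\big)\ge0.$$
Letting $\varepsilon\downarrow0$ exhibits $2U$ as a decreasing limit of plurisubharmonic functions.

**(3)⇒(1).** Take the classes of the two matrix sequences in a tracial ultraproduct of the matrix algebras.

**(2)⇒(3).** The proof has four steps. Throughout, $\mathbb D$ is the open unit disc and $C$ denotes absolute constants.

### Step 1. A holomorphic function on the bidisc

Define
$$\gamma(z,w)=(1+zw,\ z+w,\ -i(z-w)),\qquad u=U\circ\gamma.$$
Then $\gamma(\lambda e^{i\theta},\lambda e^{-i\theta})=(1+\lambda^2,2\lambda\cos\theta,2\lambda\sin\theta)$, and so
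$$u(\lambda e^{i\theta},\lambda e^{-i\theta})=\int\log|1-2t\lambda+\lambda^2|\,d\mu_\theta(t).\tag{2}$$
For $\lambda\ne0$ this follows from homogeneity. It also holds at $\lambda=0$, since both sides are subharmonic.

The function $u$ is plurisubharmonic on $\mathbb C^2$. Since $U$ is bounded above on the unit sphere,
$$u(z,w)\le c_U+\log(1+|z|)+\log(1+|w|).\tag{3}$$

We claim that $u$ is pluriharmonic on $\mathbb D^2$. Let $u^\circ(z,w)$ be the average of $u(e^{i\alpha}z,e^{i\beta}w)$ over $\alpha,\beta$. It is nondecreasing in $|z|$ and in $|w|$. The right side of (2) is harmonic on $\mathbb D$ and vanishes at $0$, so $u^\circ(\rho,\rho)=0$ for $0\le\rho<1$. Hence $u^\circ=0$ on $\mathbb D^2$.

It follows that the positive measure $\Delta u$ annihilates every torus-invariant test function on $\mathbb D^2$. So $u$ is harmonic there. Its complex Hessian is positive semidefinite with trace zero, and therefore vanishes. This proves the claim.

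Write $u=\operatorname{Re}F$ on $\mathbb D^2$, with $F$ holomorphic and $F(0,0)=0$. For a probability measure $\mu$ on $[-1,1]$ put
$$\mathcal L_\mu(\lambda)=\int\log(1-2t\lambda+\lambda^2)\,d\mu(t)\qquad(\lambda\in\mathbb D),$$
using the branch that vanishes at $0$. By (2),
$$F(\lambda e^{i\theta},\lambda e^{-i\theta})=\mathcal L_{\mu_\theta}(\lambda).\tag{4}$$

Put $f^\sharp(z,w)=\overline{f(\bar w,\bar z)}$. Taking $\lambda$ real in (4) shows that $F(z,\bar z)$ is real. Thus the holomorphic function $F-F^\sharp$ vanishes on the totally real plane $w=\bar z$, and $F^\sharp=F$.

### Step 2. A polynomial without zeros

Let $0<\delta\le1/4$, $r=(1+4\delta)^{-1}$ and $F_r(z,w)=F(rz,rw)$.

**Lemma 6.** There is an absolute constant $C_0$ with the following property. Let $m,k\ge1$ be integers with $k\ge C_0\delta^{-1}\log(1/\delta)$. Then there is a polynomial $q=q^\sharp$, of degree at most $m+k$ in each variable, such that
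$$q=e^{mF_r}(1+E),\qquad |E|\le\tfrac12\quad\text{on }\overline{\mathbb D}^2.$$

*Proof.* Write $\zeta=(z,w)$ and $D_t=(t\mathbb D)^2$. The function $F_r$ is holomorphic on $D_{1+4\delta}$. Choose $\chi\in C_c^\infty(D_{1+4\delta})$ with $0\le\chi\le1$, $\chi=1$ on $D_{1+2\delta}$, and $|\bar\partial\chi|\le C/\delta$. Set
$$\psi=\log\max\Big(1,\frac{|z|}{1+\delta},\frac{|w|}{1+\delta}\Big),\qquad\varphi(\zeta)=2m\,u(r\zeta)+2k\psi(\zeta),\qquad g=e^{mF_r}\bar\partial\chi.$$
The weight $\varphi$ is plurisubharmonic, and $|e^{mF_r}|^2e^{-\varphi}=e^{-2k\psi}$ on $D_{1+4\delta}$. This cancellation makes the estimates independent of $m$ and $U$.

On the support of $g$ we have $\psi\ge\log\frac{1+2\delta}{1+\delta}\ge\delta/2$. Hörmander's theorem therefore gives $v$ with $\bar\partial v=g$ and
$$\int|v|^2e^{-\varphi}(1+|\zeta|^2)^{-2}\le C\delta^{-2}e^{-k\delta}.\tag{5}$$
The function $q=\chi e^{mF_r}-v$ is entire.

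On $D_{1+\delta}$ we have $\chi=1$ and $\psi=0$. There the holomorphic function $E=qe^{-mF_r}-1$ satisfies $|E|^2=|v|^2e^{-\varphi}$. By (5) and the mean value inequality on bidiscs of radius $\delta$,
$$|E|^2\le C\delta^{-6}e^{-k\delta}\le C\delta^{C_0-6}\quad\text{on }\overline{\mathbb D}^2.$$
This is at most $1/4$ if $C_0$ is large enough.

By (3) and (5),
$$\int|q|^2\big[(1+|z|)(1+|w|)\big]^{-2(m+k)}(1+|\zeta|^2)^{-2}<\infty.$$
The weight here is torus-invariant. By Parseval's identity, each monomial $z^iw^j$ that occurs in $q$ is itself square integrable against it. Integrating over $|w|\le1$ forces $2i-2(m+k)-4<-2$, that is, $i\le m+k$. Likewise $j\le m+k$.

Finally, replace $q$ by $(q+q^\sharp)/2$. Since $F_r^\sharp=F_r$, this replaces $E$ by $(E+E^\sharp)/2$. ∎

### Step 3. Construction of the matrices

Put $N=m+k+1$ and define the polynomials
$$\tilde q(z,w)=(zw)^{N-1}q(1/w,1/z),\qquad p=q+zw\,\tilde q.$$
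Since $q=q^\sharp$, we have $p=p^\sharp$, and $|\tilde q|=|q|$ on the unit torus. As $q$ has no zeros on $\overline{\mathbb D}^2$, the maximum principle gives $|\tilde q/q|\le1$ there. So on $\mathbb D^2$,
$$p=e^{mF_r}(1+E)(1+E'),\qquad E'=zw\,\tilde q/q,\quad|E'|<1.\tag{6}$$
In particular $p$ has no zeros on $\mathbb D^2$. Also $p(0,0)=1+E(0,0)$ is real and positive.

We claim that $p=P\circ\gamma$ for a real homogeneous polynomial $P$ of degree $N$. By construction, $p$ is a linear combination of the polynomials
$$z^iw^j+z^{N-j}w^{N-i},\qquad0\le i,j\le N.$$
Suppose $l=i-j\ge0$; the other case is symmetric. With $t=zw$ and $d=N-l$, this polynomial equals $z^l(t^j+t^{d-j})$. By the fundamental theorem on symmetric polynomials, $t^j+t^{d-j}$ is a linear combination of the polynomials $t^h(1+t)^{d-2h}$ with $0\le2h\le d$. Hence $p$ is a homogeneous polynomial of degree $N$ in $z$, $w$ and $1+zw$, and so $p=P\circ\gamma$ with complex $P$.

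Since $\gamma(\bar w,\bar z)=\overline{\gamma(z,w)}$ and $p=p^\sharp$, conjugating the coefficients of $P$ does not change $P\circ\gamma$. Taking real parts of the coefficients proves the claim.

We have $P(1,0,0)=p(0,0)>0$. Every $s\in\mathbb C\setminus[-1,1]$ equals $(\lambda+\lambda^{-1})/2$ for some $0<|\lambda|<1$, and then
$$(2\lambda)^NP(s,\cos\theta,\sin\theta)=p(\lambda e^{i\theta},\lambda e^{-i\theta})\ne0.$$
So all roots of $P(\cdot,\cos\theta,\sin\theta)$ lie in $[-1,1]$. The Helton–Vinnikov theorem gives real symmetric $N\times N$ matrices with $P=p(0,0)\det(s-xA-yB)$. They satisfy $\|A_\theta\|\le1$, and
$$p(\lambda e^{i\theta},\lambda e^{-i\theta})=p(0,0)\exp\big(N\mathcal L_{\mu_{A_\theta}}(\lambda)\big).\tag{7}$$

### Step 4. The error estimate

Fix $\theta$ and write $\mu=\mu_\theta$ and $\nu=\mu_{A_\theta}$. Put
$$G(\lambda)=N\mathcal L_\nu(\lambda)-m\mathcal L_\mu(r\lambda).$$
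By (4), (6) and (7), $G$ is the value at $(\lambda e^{i\theta},\lambda e^{-i\theta})$ of $\log(1+E)+\log(1+E')-\log p(0,0)$, with principal logarithms. Hence $|\operatorname{Im}G|\le\pi$ on $\mathbb D$.

Let $\tilde\mu,\tilde\nu$ be the even probability measures on $\mathbb R/2\pi\mathbb Z$ whose images under the cosine are $\mu,\nu$. Let $\mathcal P_\rho(\phi)=\sum_{j\in\mathbb Z}\rho^{|j|}e^{ij\phi}$ be the Poisson kernel. From
$$\mathcal L_\mu(\lambda)=-2\sum_{j\ge1}\frac{\lambda^j}{j}\int\cos j\phi\,d\tilde\mu(\phi)$$
we obtain
$$\partial_\phi\operatorname{Im}G(\rho e^{i\phi})=(N-m)-N\,\mathcal P_\rho*\tilde\nu+m\,\mathcal P_{r\rho}*\tilde\mu.\tag{8}$$

Let $f\in C^1$ with $|f'|\le1$ and $f(0)=0$. Put $h=f\circ\cos$, so that $|h|,|h'|\le1$, and let $h_r$ be the Poisson integral of $h$ at radius $r$. Integrate (8) against $h\,d\phi/2\pi$, integrate by parts, and let $\rho\uparrow1$. This gives
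$$\Big|N\int h\,d\tilde\nu-m\int h_r\,d\tilde\mu\Big|\le\pi+(N-m).$$
Moreover $|h_r|\le1$, and
$$|h_r-h|\le\frac1{2\pi}\int_{-\pi}^\pi|\phi|\,\mathcal P_r(\phi)\,d\phi\le C\delta\log(1/\delta).$$
Therefore
$$W_1(\nu,\mu)\le\frac{\pi+2(k+1)}N+C\delta\log(1/\delta).$$

Given $N$, choose $\delta=N^{-1/2}$, $k=\lceil C_0\delta^{-1}\log(1/\delta)\rceil$ and $m=N-k-1$. These choices are admissible once $N$ exceeds an absolute constant, and they give the required bound. For the remaining $N$, take $A=B=0$ and enlarge $C$. Theorems 1 and 3 are proved. ∎

No rate better than order $1/N$ is possible, as a uniformly distributed $a$ shows. I do not know the optimal rate.

*Proof of Corollary 2.* After rescaling, Theorem 1 gives uniformly bounded $A_N,B_N$ with $\operatorname{tr}(xA_N+yB_N)^m\to\tau(xa+yb)^m$ for all real $x,y$ and all $m$. The coefficients of these polynomials are the shuffle traces, so these converge.

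Now move each eigenvalue of $A_N$ to the nearest point of $I$. In the normalized trace norm this changes $A_N$ by $\int\operatorname{dist}(t,I)\,d\mu_{A_N}(t)$, which tends to $0$. Treat $B_N$ in the same way. The trace of each fixed word changes by $o(1)$. ∎

## 3. Three operators: proof of Theorem 4

Kirchberg [K, Proposition 4.6] showed that Connes' embedding problem is equivalent to the approximability of Gram matrices of unitaries. By [JNVWY], there are therefore unitaries $u_1,\dots,u_r$ in a II$_1$ factor $(M_0,\tau_0)$ such that $(\tau_0(u_i^*u_{i'}))_{i,i'}$ is not a limit of matrices $(\operatorname{tr}U_i^*U_{i'})_{i,i'}$ with $U_i$ unitary matrices.

This is an open condition, so we may assume that each $u_i$ has finite spectrum. Write its spectral decomposition as $u_i=\sum_{j\in J_i}\omega_je_j$, where the sets $J_i$ partition $\{1,\dots,d\}$.

Let $M=M_{d+1}(\mathbb C)\otimes M_0$, with matrix units $E_{ij}$ for $0\le i,j\le d$, and let $p_j=E_{jj}\otimes1$. Define
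$$a=\sum_{j=0}^d jp_j,\qquad b=a^2,\qquad c=\sum_{j=1}^d(E_{0j}+E_{j0})\otimes e_j.$$
Suppose that approximating triples exist. We will recover the Gram matrix of the $u_i$ from them.

**Passing to an ultraproduct.** Take $R>\max(\|a\|,\|b\|,\|c\|)$, and let $\hat A_k$ be $A_k$ with its eigenvalues truncated to $[-R,R]$. For $2l\ge p\ge1$,
$$\limsup_k\operatorname{tr}|A_k-\hat A_k|^p\le R^{p-2l}\tau(a^{2l}),$$
and the right side tends to $0$ as $l\to\infty$. The same holds for $B_k$ and $C_k$. By Hölder's inequality we may assume that the triples are uniformly bounded.

They then define self-adjoint elements $a',b',c'$ of a tracial ultraproduct $(Q,\sigma)$ of matrix algebras. Each real linear combination of $a',b',c'$ has the same distribution as the corresponding combination of $a,b,c$.

**Recovering the projections $p_j$.** For $0\le j\le d$, the element
$$X_j^\pm=b'-(2j\pm1)a'+j(j\pm1)$$
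has the distribution of $(a-j)(a-j\mp1)$. This is nonnegative because $a$ has integer spectrum.

The sum $X_j^++X_j^-$ has the distribution of $2(a-j)^2$, so its kernel projection $p_j'$ has trace $1/(d+1)$. By positivity, $X_j^\pm p_j'=0$. Hence $a'p_j'=jp_j'$ and $b'p_j'=j^2p_j'$. The $p_j'$ are therefore orthogonal, and they sum to $1$.

**A family of invariants.** Put $\ell_j=s-jx-j^2y$. Any three of these linear forms are independent, by the Vandermonde determinant. Consider the homogeneous rational functions
$$T_m(s,x,y)=\tau\big[((s-xa-yb)^{-1}c)^m\big]=\tau\Big[\Big(\sum_j p_jc/\ell_j\Big)^m\Big].$$
For small real $x,y,z$,
$$-\partial_z\,\tau\log(1-xa-yb-zc)=\sum_{m\ge1}z^{m-1}T_m(1,x,y).$$
The left side depends only on the distributions of linear combinations. So the primed triple has the same functions $T_m$.

The functions $1/(\ell_i\ell_j)$, $i\le j$, are linearly independent. Indeed, given a linear relation, multiply by $\ell_i^2$ and restrict to $\ell_i=0$. This shows that the diagonal coefficients vanish. Then multiply by $\ell_i\ell_j$ and evaluate at a nonzero point where $\ell_i=\ell_j=0$. This shows that the other coefficients vanish.

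**Recovering the projections $e_j$.** We have $T_2=\sum_{i,j}\|p_icp_j\|_2^2/(\ell_i\ell_j)$. By linear independence, $p_i'c'p_j'=0$ unless exactly one of $i,j$ is zero.

Let $Q_0=p_0'Qp_0'$, with normalized trace $\sigma_0$, and put $h_j=p_0'c'p_j'c'p_0'$ for $j\ge1$. In the expansion of $T_{2m}$, for either triple, the indices alternate between zero and nonzero values. Cancelling the common factor $2\ell_0^{-m}/(d+1)$ gives
$$\sigma_0\Big[\Big(\sum_{j\ge1}h_j/\ell_j\Big)^m\Big]=\tau_0\Big[\Big(\sum_{j\ge1}e_j/\ell_j\Big)^m\Big]\qquad(m\ge1).\tag{9}$$

Multiplying by $\ell_j^m$ and restricting to $\ell_j=0$ gives $\sigma_0(h_j^m)=\tau_0(e_j)$ for all $m\ge1$. Thus $\sigma_0((h_j^2-h_j)^2)=0$, and $h_j$ is a projection. The case $m=2$ of (9) gives $\sigma_0(h_jh_{j'})=\tau_0(e_je_{j'})$ for all $j,j'$.

Consequently the projections $h_j$, $j\in J_i$, are orthogonal and sum to the unit of $Q_0$. The elements $u_i'=\sum_{j\in J_i}\omega_jh_j$ are unitaries with the same Gram matrix as the $u_i$. But $Q_0$ is again a tracial ultraproduct of matrix algebras, and its unitaries lift to sequences of unitary matrices. This contradicts the choice of the $u_i$. ∎

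## 4. Spectral shift: proof of Theorem 5

### 4.1. Reduction to test functions

Use the convention $g(\lambda)=\int\hat g(x)e^{ix\lambda}dx$. Let $\Sigma=\{s\in[0,1]^{n+1}:\sum s_j=1\}$, with the measure $ds_1\cdots ds_n$ of mass $1/n!$. Put
$$K(x)=\int_\Sigma\tau\big(e^{is_0x(H+V)}Ve^{is_1xH}\cdots Ve^{is_nxH}\big)\,ds,\qquad\Lambda(g)=\int\hat g(x)K(x)\,dx.$$
Hölder's inequality gives $|K|\le\tau(|V|^n)/n!$, so $\Lambda$ is a tempered distribution. Iterating Duhamel's formula gives the standard identities
$$\tau\mathcal R_n(e^{ix\,\cdot},H,V)=(ix)^nK(x),\qquad\tau\mathcal R_n(f,H,V)=\Lambda(f^{(n)})$$
for Schwartz $f$. It suffices to prove the following statement.

> $(*)$ If $g\in C_c^\infty(\mathbb R)$, $0\le g\le1$ and $\int g\le L<\infty$, then $\Lambda(g)$ is real and satisfies the bounds on $\int_\Omega\eta_n$ in (1).

Indeed, $\Psi_L(v)\le v^n/n!$, and every real test function with $|g|\le1$ is a difference of two test functions with values in $[0,1]$. So $(*)$ implies that $\Lambda$ is a finite real measure.

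Approximating indicator functions gives the bounds for open sets. Regularity and continuity in $L$ extend them to Borel sets. The case $L=0$ shows that $\Lambda$ has a density $\eta_n$. It is unique because an integrable polynomial vanishes.

### 4.2. A positivity lemma for matrices

Let $A,B$ be Hermitian matrices. By the Paley–Wiener–Schwartz theorem there is a compactly supported distribution $\mathcal W$ in the variables $(\lambda,v)\in\mathbb R^2$ with $\langle\mathcal W,e^{i(x\lambda+yv)}\rangle=\operatorname{Tr}e^{i(xA+yB)}$. For every smooth $f$ it satisfies
$$\langle\mathcal W,f(x\lambda+yv)\rangle=\operatorname{Tr}f(xA+yB).\tag{10}$$

For a function of one or two variables put $\mathsf Hf(\xi)=\int_0^1f(t\xi)\frac{1-t}t\,dt$. Heinävaara's theorem [He] provides a positive measure $\mu$ on $\mathbb R^2$ such that
$$\operatorname{Tr}(\mathsf Hf)(xA+yB)=\int f(x\lambda+yv)\,d\mu$$
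for all real $x,y$, whenever $f$ is measurable, $f(0)=0$ and $f(t)/t$ is locally integrable.

Taking $f(t)=|t|$, and then $f\ge0$ supported far from $0$, shows that $\mu$ has finite first moment and bounded support. Taking powers $f(t)=t^j$ gives $\langle\mathcal W,\mathsf H\psi\rangle=\int\psi\,d\mu$ for polynomials $\psi$ with $\psi(0,0)=0$. By density in $C^\infty(\mathbb R^2)$, this holds for all smooth $\psi$ with $\psi(0,0)=0$. Hence
$$\langle\mathcal W,\mathsf H\psi\rangle\ge0\quad\text{if }\psi\text{ is smooth, }\psi\ge0\text{ and }\psi(0,0)=0.\tag{11}$$

The next lemma can also be deduced from the pinching formula of Dinh, Le and Vuong [DLV].

**Lemma 7.** Let $\Phi\in C^\infty(\mathbb R^2)$ and $\Psi\in C^2(\mathbb R)$ be real. Suppose that $\Theta=\Phi(\lambda,v)+\Psi(v)$ is convex in $v$, and that $\Theta=\partial_v\Theta=0$ at $v=0$. Then $\langle\mathcal W,\Phi\rangle+\operatorname{Tr}\Psi(B)\ge0$.

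*Proof.* Let $\kappa\ge0$ be a mollifier supported in the unit disc. The function $\Xi=(\Theta\mathbf 1_{v>0})*\kappa$ is smooth, convex in $v$, and zero for $v\le-1$. Put $\psi=\partial_v^2\Xi\ge0$.

For $R>1$, apply (11) to the pair $(A,B+R)$ and the function $\psi(\lambda,v-R)$. The distribution of this pair is $\mathcal W$ translated by $(0,R)$. After the substitution $t=1-s/R$ we get $\langle\mathcal W,\Xi_R\rangle\ge0$, where
$$\Xi_R(\lambda,v)=\int_0^R\psi\big((1-\tfrac sR)\lambda,\ (1-\tfrac sR)v-s\big)\,\frac{s\,ds}{1-s/R}.$$
The integrand vanishes for $s\ge|v|+1$. So, as $R\to\infty$,
$$\Xi_R\to\int_0^\infty s\,\psi(\lambda,v-s)\,ds=\Xi$$
locally uniformly with all derivatives. Thus $\langle\mathcal W,\Xi\rangle\ge0$.

Replacing $B$ by $-B$ treats $\Theta\mathbf 1_{v<0}$. Hence $\langle\mathcal W,\Theta*\kappa\rangle\ge0$. Now shrink $\kappa$ to a point mass. We have $\Phi*\kappa\to\Phi$ in $C^\infty$, and by (10) the contribution of $\Psi$ tends to $\operatorname{Tr}\Psi(B)$. ∎

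### 4.3. Proof of $(*)$ for matrices

Let $(H,V)=(A,B)$ and $\tau=\operatorname{Tr}$. Put
$$f(\lambda)=\int\hat g(x)(ix)^{-n}\Big(e^{ix\lambda}-\sum_{j<n}\frac{(ix\lambda)^j}{j!}\Big)dx.$$
Then $f$ is real and $f^{(n)}=g$. Since $\mathcal R_n$ annihilates polynomials of degree less than $n$, we have $\Lambda(g)=\operatorname{Tr}\mathcal R_n(f,A,B)$.

**The case $n=1$.** When a positive rank-one matrix of norm $\beta$ is added, the eigenvalues interlace. They therefore move through non-overlapping intervals of total length $\beta$. So $\operatorname{Tr}f$ increases by an amount between $0$ and $\min(\beta,L)=\Psi_L(\beta)$. Add the rank-one spectral components of $B_+$ and subtract those of $B_-$, one at a time.

**The case $n=2$.** Let $D(X)=\operatorname{Tr}[f(A+X)-f(A)-f'(A)X]$. In an eigenbasis of $A+tX$,
$$\frac{d^2}{dt^2}\operatorname{Tr}f(A+tX)=\sum_{i,j}\frac{f'(\lambda_i)-f'(\lambda_j)}{\lambda_i-\lambda_j}|X_{ij}|^2,$$
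and the divided differences lie in $[0,1]$. Hence $0\le D(X)\le\frac12\operatorname{Tr}X^2$.

The values of $f'$ lie in an interval of length at most $L$. So the gradient $f'(A+X)-f'(A)$ of $D$ has operator norm at most $L$. Let $X$ be $B$ with its eigenvalues truncated to $[-L,L]$. Then
$$0\le D(B)\le\tfrac12\operatorname{Tr}X^2+L\operatorname{Tr}|B-X|=\operatorname{Tr}\Psi_L(|B|).$$

**The case $n\ge3$.** By (10), $\Lambda(g)=\langle\mathcal W,\Phi\rangle$, where
$$\Phi(\lambda,v)=f(\lambda+v)-\sum_{j<n}\frac{f^{(j)}(\lambda)v^j}{j!}=\int_0^v\frac{(v-s)^{n-1}}{(n-1)!}\,g(\lambda+s)\,ds.$$
We have $\Phi=\partial_v\Phi=0$ at $v=0$, and
$$\partial_v^2\Phi=(\operatorname{sgn}v)^n\int_0^{|v|}\frac{(|v|-s)^{n-3}}{(n-3)!}\,g(\lambda+s\operatorname{sgn}v)\,ds.$$
The kernel is nonincreasing in $s$, while $0\le g\le1$ and $\int g\le L$. So the last integral lies between $0$ and
$$\int_0^{\min(|v|,L)}\frac{(|v|-s)^{n-3}}{(n-3)!}\,ds=\Psi_L''(|v|).$$
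For even $n$, apply Lemma 7 to $\Phi$ and to $\Psi_L(|v|)-\Phi$. For odd $n$, apply it to $\Psi_L(v_+)-\Phi$ and to $\Psi_L(v_-)+\Phi$. This proves $(*)$ for matrices.

### 4.4. Proof of $(*)$ in general

**Finite trace and bounded $H$.** The statement is invariant under scaling $\tau$, so assume $\tau(1)=1$. Corollary 2 gives uniformly bounded matrices $A_N,B_N$ whose shuffle traces converge to those of $H,V$. Since
$$(ix)^nK(x)=\sum_{j\ge0,\ l\ge n}\frac{(ix)^{j+l}}{(j+l)!}\,\tau S_{j,l}(H,V),$$
the corresponding functions $K_N$ converge to $K$ pointwise. They are uniformly bounded, so $\Lambda_N(g)\to\Lambda(g)$. The bounds in (1) also converge, since $\mu_{B_N}\to\mu_V$. Thus $(*)$ holds.

**The general case.** Let $H_j=h_j(H)$, where the $h_j$ are finite-valued real Borel functions with $h_j(t)\to t$ for every $t$. Let $V_j=V\mathbf 1_{(1/j,\infty)}(|V|)$.

Fix $j$. The support projection $e$ of $V_j$ has finite trace. Let $p_i$ be the finitely many eigenprojections of $H_j$, and let $e_i$ be the range projection of $p_ie$. Then $e_i\le p_i$ and $\tau(e_i)\le\tau(e)$. So $e'=\sum e_i$ is a projection of finite trace that commutes with $H_j$ and dominates $e$. The function $K_j$ of the pair $(H_j,V_j)$ can therefore be computed in $e'Me'$, and $(*)$ holds for this pair.

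As $j\to\infty$, $V_j\to V$ both in norm and in $L^n(\tau)$. The spectral theorem gives $e^{ixH_j}\to e^{ixH}$ strongly, and the Dyson series then gives $e^{ix(H_j+V_j)}\to e^{ix(H+V)}$ strongly. If a bounded sequence $X_j\in M$ converges strongly to $X$, then $X_jV_j\to XV$ in $L^n(\tau)$. Cyclicity of the trace, Hölder's inequality and dominated convergence now show that $K_j\to K$ pointwise and boundedly.

Finally, $\tau\Psi_L((V_j)_\pm)\le\tau\Psi_L(V_\pm)$. So $(*)$ passes to the limit, and Theorem 5 is proved. ∎

## References

[BCDLT] H. Bercovici, B. Collins, K. Dykema, W. S. Li, D. Timotin, *Intersections of Schubert varieties and eigenvalue inequalities in an arbitrary finite factor*, J. Funct. Anal. 258 (2010).

[Br] L. G. Brown, *Lidskii's theorem in the type II case*, in Geometric Methods in Operator Algebras (Kyoto, 1983), Longman, 1986.

[CD] B. Collins, K. Dykema, *A linearization of Connes' embedding problem*, New York J. Math. 14 (2008).

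[D] T. H. Dinh, *Fixed-occurrence cases of the shuffle-word-embedding conjecture*, arXiv:2611.12498.

[DHL] T. H. Dinh, M. T. Ho, C. T. Le, *The corrected BMV conjecture and centrality in finite von Neumann algebras*, arXiv:2612.04952.

[DLV] T. H. Dinh, C. T. Le, T. D. Vuong, *Positive planar measures for spectral pinching and the corrected BMV conjecture*, arXiv:2610.31851.

[DS] J. Duval, N. Sibony, *Polynomial convexity, rational convexity, and currents*, Duke Math. J. 79 (1995).

[He] O. Heinävaara, *Tracial joint spectral measures*, Invent. Math. (2025); arXiv:2310.03227.

[Hö] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

[HS] D. Hundertmark, B. Simon, *An optimal $L^p$-bound on the Krein spectral shift function*, J. Anal. Math. 87 (2002).

[HV] J. W. Helton, V. Vinnikov, *Linear matrix inequality representation of sets*, Comm. Pure Appl. Math. 60 (2007).

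[JNVWY] Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, *MIP\*=RE*, arXiv:2001.04383.

[K] E. Kirchberg, *On non-semisplit extensions, tensor products and exactness of group C\*-algebras*, Invent. Math. 112 (1993).

[LPR] A. S. Lewis, P. A. Parrilo, M. V. Ramana, *The Lax conjecture is true*, Proc. Amer. Math. Soc. 133 (2005).

[LS] E. H. Lieb, R. Seiringer, *Equivalent forms of the Bessis–Moussa–Villani conjecture*, J. Stat. Phys. 115 (2004).

[PaS] S. Pal, O. M. Shalit, *Spectral sets and distinguished varieties in the symmetrized bidisc*, J. Funct. Anal. 266 (2014).

[PRT] L. Păunescu, F. Rădulescu, A. Thom, *The Bessis–Moussa–Villani conjecture in finite von Neumann algebras*, arXiv:2611.23122.

[PS1] C. Pradhan, A. Skripka, *Positivity of spectral shift functions and infinite-dimensional BMV conjecture*, arXiv:2512.05587.

[PS2] C. Pradhan, A. Skripka, *BMV conjecture and positivity of spectral shift for relatively Schatten perturbations*, arXiv:2611.05879.

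[PSS] D. Potapov, A. Skripka, F. Sukochev, *Spectral shift function of higher order*, Invent. Math. 193 (2013).

[PW] J. E. Pascoe, H. J. Woerdeman, *The degree one Laguerre–Pólya class and the shuffle-word-embedding conjecture*, Canad. Math. Bull. (2024).

[R] W. Rudin, *Function Theory in Polydiscs*, Benjamin, 1969.

[St] H. R. Stahl, *Proof of the BMV conjecture*, Acta Math. 211 (2013).
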